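\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\def\rr{\mathbb R}
\def\zz{\mathbb Z}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\one{\mathbf 1}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PL{\mathrm{PL}}
\def\Diff{\mathrm{Diff}}
\def\id{\mathrm{id}}
\def\Si{\Sigma}
\def\ptl{\partial}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Mutations generate the tropical Cremona group up to linear isotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study piecewise linear automorphisms of the lattice $\zz^n$. In every dimension, we prove that such a map factors into linear maps and one elementary mutation if and only if it is linearly isotopic to a linear map. There are two main consequences. First, every map factors when $n\le 4$, so the piecewise integral projective groups of $S^2$ and $S^3$ are finitely generated. Second, for $n=5$ the obstruction to factorization is exactly the smooth mapping class group of~$S^4$.
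\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $G_n$ be the group of homeomorphisms of $\rr^n$ that are linear on the cones of some fan and map $\zz^n$ onto itself. We call it the \emph{tropical Cremona group}. Besides $\GL_n(\zz)$, it contains the \emph{mutation}
$$
\mu(x_1,x_2,\ldots,x_n)\,=\,\big(x_1+\max\{x_2,0\},\,x_2,\ldots,x_n\big).
$$
Denote by $M_n$ the subgroup generated by $\GL_n(\zz)$ and~$\mu$. A \emph{linear isotopy} is a continuous path of homeomorphisms of $\rr^n$, all of which are linear on the cones of one and the same fan. The maps along the path need not be integral.

\begin{thm}[factorization into mutations]\label{t:main}
For every $n$, a map $g\in G_n$ lies in $M_n$ if and only if it is linearly isotopic to a linear map.
\end{thm}

Thus the only obstruction to factorization is topological. In low dimensions this obstruction vanishes.

\begin{thm}[tropical Noether theorem]\label{t:low}
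For $n\le 4$, the group $G_n$ is generated by $\GL_n(\zz)$ and~$\mu$. In particular, it is finitely generated.
\end{thm}

We mark orientation preserving subgroups by a plus sign. The group $G_2^+$ is Thompson's group~$T$. In this case the generators above were studied by Usnich \cite{Usn06} in connection with symplectic birational maps of the plane, see also \cite{Bla13}. For larger~$n$, the group $G_n$ acts on the sphere $S^{n-1}$ by piecewise integral projective maps. Thurston proposed such groups as higher dimensional versions of Thompson's groups, and finite generation is the basic question about them. We refer to \cite[\S7]{CFP96}, where the underlying space is a simplex. We are not aware of an earlier proof of finite generation for any $n\ge 3$. For contrast, the classical Cremona group has no Noether theorem beyond the plane \cite{Pan99}.

In the next dimension, the problem turns out to be a well-known problem of smooth topology.

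\begin{thm}[dimension five]\label{t:five}
The group $M_5^+$ is the commutator subgroup of $G_5^+$, and
$$
G_5^+/M_5^+\,\cong\,\pi_0\,\Diff^+(S^4).
$$
In particular, $G_5=M_5$ if and only if every orientation preserving diffeomorphism of $S^4$ is isotopic to the identity. Also, $G_5$ is finitely generated if and only if $\pi_0\,\Diff^+(S^4)$ is.
\end{thm}

The last result gives a finitely generated infinite simple group of homeomorphisms of every sphere of dimension at least two. By Theorem~\ref{t:low}, it also shows that $G_3^+$ and $G_4^+$ are simple.

\begin{thm}\label{t:simple}
For every $n\ge3$, the group $M_n^+$ is simple.
\end{thm}

These results belong to the factorization theory of toric birational maps. The weak factorization theorem is due to Morelli \cite{Mor96} and W\l odarczyk \cite{Wlo97}. Adiprasito and Pak \cite{AP26} proved the weighted strong factorization theorem, and Tschinkel and Zhang \cite{TZ26} recently proved Oda's unweighted conjecture in dimension three. We do \emph{not} settle Oda's conjecture in higher dimensions, see~\S\ref{ss:oda}. We use weak factorization in the proof of Theorem~\ref{t:main}, and the theorem of Adiprasito and Pak in the proof of Theorem~\ref{t:five}.

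Our main tool is an integral flow attached to a real fan and a direction. Its combinatorics is that of Morelli's cobordisms and of line shellings \cite{BM71}, and we borrow the word ``anchor'' for the direction from \cite{AP26}. The new point is that moving the fan changes the flow only by mutations. Section~\ref{s:smooth} follows the smoothing methods of Whitehead \cite{Whi40} and Munkres \cite{Mun60}. Links between simplexwise linear maps and diffeomorphisms go back to Kuiper \cite{Kui65}, see also \cite{BCH84}.

\section{Basic definitions and notation}\label{s:def}

All fans are finite, complete and simplicial, but not necessarily rational. We identify a face $\tau$ with the cone it spans, and write $\langle\tau\rangle$ for its linear span. For a fan $\Si$ in a space $V$, the link of $\tau$ projects to the \emph{link fan} $\Si/\tau$ in $V/\langle\tau\rangle$. A fan in $\rr^n$ is \emph{smooth} if every maximal cone is spanned by a basis of~$\zz^n$.

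Let $\PL_n$ be the group of homeomorphisms of $\rr^n$ that are linear on the cones of some fan. Let $\cL_n\subseteq\PL_n$ consist of the maps linearly isotopic to a linear map. This is a subgroup. Indeed, suppose $g_t$ joins a linear map $A$ to $g$, and $h_t$ joins a linear map $B$ to~$h$. Then $Ah_t$ followed by $g_th$ joins $AB$ to $gh$, while $A^{-1}g_tg^{-1}$ joins $g^{-1}$ to $A^{-1}$. Since $\mu\in\cL_n$, we have $M_n\subseteq\cL_n$. We set $M_1=\{\pm1\}$ and $M_0=\{1\}$.

\subsection{Polytopal fans}
A fan is \emph{polytopal} if it carries a \emph{strictly convex} function, that is, a convex function whose domains of linearity are the maximal cones. This property survives small motions of the rays, and passes to link fans, products and stellar subdivisions.

An iterated stellar subdivision $\Si^*$ of any fan $\Si$ carries a function that is strictly convex on each cone of~$\Si$. Adding a large multiple of a second function gives the following standard fact.
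\begin{equation}\label{eq:star}
\text{If $\Si^*$ refines a polytopal refinement of $\Si$, then $\Si^*$ is polytopal.}
\end{equation}
Recall also that $\Si^*$ can be chosen to refine any given fan \cite[Lemma~4]{Zee63}.

\begin{lemma}\label{l:family}
Let $g_a\in\PL_n$ be a compact continuous family of maps, linear on the cones of one fan. Every fan $\Si$ has an iterated stellar subdivision $\Si^*$ such that all $g_a$ are linear on its cones, and all fans $g_a\Si^*$ are polytopal.
\end{lemma}

\begin{proof}
We may assume that all $g_a$ are linear on the cones of~$\Si$. Cut $g_a\Si$ by the hyperplanes spanned by its cones, and triangulate by stellar subdivisions. This gives a refinement $R$ of $\Si$ with $g_aR$ polytopal. The same $R$ works for nearby parameters, so finitely many refinements suffice. Choose $\Si^*$ refining all of them, and apply \eqref{eq:star} to $g_a\Si^*$.
\end{proof}

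For a single $g\in G_n$ and a rational $\Si$, all choices can be made rational. After further stellar subdivisions, both $\Si^*$ and $g\Si^*$ are then smooth.

A fan is a \emph{twisted product} of $K_1$ and $K_2$ if its complex is the join $K_1*K_2$, and the cones of $K_1$ fill a linear subspace~$U$. We view $K_1$ as a fan in $U$, and $K_2$ as a fan in $V/U$. Choose a complement to $U$ and shrink the $U$-components of the rays of $K_2$ to zero. This deforms the fan to the product $K_1\times K_2$, through fans linearly isomorphic to the original one. Hence a twisted product is polytopal if and only if both factors are.

\subsection{Charts}
For a simplicial complex $T$, let $C(T)$ be the set of nonnegative vectors, indexed by the vertices, whose support is a face. Note that $C(T*T')=C(T)\times C(T')$. We write $\one_\tau$ for the indicator vector of a face. A homeomorphism between such spaces is \emph{integral} if it is homogeneous, piecewise linear, and bijective on lattice points. If $T'$ is the stellar subdivision of $T$ at $\tau$, we identify $C(T')$ with $C(T)$ by sending the new vertex to~$\one_\tau$.

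A \emph{chart} is an integral homeomorphism $C(T)\to\rr^n$. A \emph{class} of charts is an orbit under composition with~$M_n$. A smooth fan $\Si$ has a tautological chart $\iota_\Si$, which sends each vertex to the primitive vector on its ray. A \emph{blowup} of $\Si$ is the stellar subdivision at $\iota_\Si(\one_\tau)$ for some face~$\tau$. It does not change the tautological chart.

We quote two factorization theorems.

\begin{thm}[\cite{Mor96,Wlo97}, in the projective form of {\cite[\S2.7]{AKMW02}}]\label{t:weak}
Any two smooth polytopal fans in $\rr^n$ are connected by blowups and their inverses, through smooth polytopal fans.
\end{thm}

\begin{thm}[{\cite[Theorem~1.1]{AP26}}]\label{t:AP}
Any two triangulations of a geometric complex have a common iterated stellar subdivision.
\end{thm}

\section{Planar case}\label{s:plane}

The following example shows where the mutation comes from. Take the four quadrants of the plane, and let $s=e_2$. In each quadrant, expand $s$ in the two generators, and replace each coefficient by its sign. The resulting vector is $e_2$ in all four cases, so we get the vertical flow.

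Now tilt the ray $e_2$ slightly to the left, keeping $s$ fixed. In the two upper cones, the signs become $(+,+)$ with respect to the generators $(e_1,e_2)$, and $(-,+)$ with respect to $(-e_1,e_2)$. Read these signs in the original integer coordinates. The velocity is now $e_1+e_2$ in the upper half-plane, and is still $e_2$ in the lower one. In time $t$, the point $(y,0)$ moves to $(y+\max\{t,0\},\,t)$. So the two flows differ by~$\mu$.

In the next two sections we show that the same happens in every dimension.

\section{General construction, preparation}\label{s:flow}

Fix a polytopal fan $\Si$ in a space $V$ of dimension $n\ge1$, with complex $T$ and ray generators~$b_i$. Fix also a nonzero vector $s\in V$, the \emph{anchor}.

\subsection{Blocks and sections}
For a maximal cone $\sigma$, write $s=\sum_{i\in\sigma}c_ib_i$. Let $\tau^+$ and $\tau^-$ be the sets of indices with $c_i>0$ and $c_i<0$, and let $\tau=\tau^+\cup\tau^-$. The expansion of $s$ is the same in all maximal cones containing~$\tau$. Hence the stars of these faces $\tau$ partition the maximal cones. We call these stars \emph{blocks}.

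A block has the form $R=\tau*K$, where $K$ is the link of~$\tau$. Its \emph{bottom} is $\ptl\tau^+*\tau^-*K$, and its \emph{top} is $\tau^+*\ptl\tau^-*K$. Lines in direction $s$ enter through the bottom and leave through the top. The block containing $-s$ has $\tau^+=\varnothing$ and no bottom. The block containing $s$ has $\tau^-=\varnothing$ and no top.

Let $h$ be a strictly convex function on~$\Si$. On a block, the derivative of $h$ along $s$ is the constant $\sum c_ih(b_i)$, which we call its \emph{level}. For generic $h$ the levels are distinct. Order the blocks $R_0,\ldots,R_m$ by level. For $1\le j\le m$, the \emph{section} $L_j$ is the intersection of $R_0\cup\dots\cup R_{j-1}$ with $R_j\cup\dots\cup R_m$.

\begin{lemma}\label{l:sec}
Every section projects bijectively to a polytopal fan in $V/\rr s$. The section $L_1$ is the top of $R_0$, and $L_m$ is the bottom of~$R_m$. For $0<j<m$, the star of $\tau^-$ in $L_j$ is the bottom of $R_j$, and replacing it with the top gives $L_{j+1}$. After a small motion of the rays and the anchor, the subcomplexes $L_j$ are still sections.
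\end{lemma}

\begin{proof}
Take $c$ strictly between the levels of $R_{j-1}$ and~$R_j$. On each line $x+ts$, the slopes of $h$ are levels, and increase from the lowest level to the highest. So $h(x+ts)-ct$ has a unique minimum, and these minima form~$L_j$. The linear pieces of $h$ are the vertices of a simple polytope in $V^*$. The projection of $L_j$ is the normal fan of the slice of this polytope by the hyperplane $\{s=c\}$, so it is polytopal.

Along each line the blocks are met in order of level, which describes the passage from $L_j$ to $L_{j+1}$. The bottom of $R_j$ projects onto a neighborhood of the relative interior of $\tau^-$, so it is the whole star. Finally, the maximal cones of level less than $c$ do not change under small motions.
\end{proof}

From now on we regard each section as a fan in $V/\rr s$.

\subsection{Flows}
We now forget the numbers $c_i$ and keep only their signs. For a block $R_j=\tau*K$, define the \emph{velocity} $v=\one_{\tau^+}-\one_{\tau^-}$ on $C(R_j)=\rr^\tau_{\ge0}\times C(K)$. For $0<j<m$ and $y\in C(L_j)$, let
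$$
\theta_j(y)=\min_{i\in\tau^-}y_i\,,\qquad H_j(y)=y+\theta_j(y)\,v .
$$
The function $\theta_j$ vanishes off the bottom of $R_j$, and $H_j:C(L_j)\to C(L_{j+1})$ is an integral homeomorphism. The set $C(R_j)$ consists of the points $y+tv$, with $y$ in the bottom and $0\le t\le\theta_j(y)$, each represented once. The two extreme blocks are described in the same way, with half-lines in place of segments.

Concatenating these segments, we obtain a flow $\Phi^t$ on $C(T)$. For every section $L$, the map
$$
F_L:\,C(L)\times\rr\to C(T),\qquad F_L(y,t)=\Phi^t(y),
$$
is an integral homeomorphism. Consecutive sections are related by
\begin{equation}\label{eq:trans}
F_{L_j}(y,t)\,=\,F_{L_{j+1}}\big(H_j(y),\,t-\theta_j(y)\big).
\end{equation}
A generic trajectory stays in the interiors of maximal cones, except at finitely many moments. By continuity, the flow is determined by its velocities on the maximal cones. In particular, it does not depend on~$h$.

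One special case will be used several times. Suppose $s$ lies in the relative interior of a face $\rho$ with link~$K$. Then $R_m$ is the star of $\rho$, and $L_m=\ptl\rho*K$. On this star, $F_{L_m}(y,t)=y+t\one_\rho$ with $t\ge0$. Hence the time coordinate $t$ of a point $x\in C(T)$ satisfies
\begin{equation}\label{eq:time}
\max\{t,0\}\,=\,\min_{i\in\rho}x_i\,,
\end{equation}
and the star of $\rho$ is the set $\{t\ge0\}$.

\section{General case of the factorization theorem}\label{s:main}

\subsection{The class of a fan}
The following proposition is the core of the paper. The fans in it are real, while the charts are integral.

\begin{prop}\label{p:class}
To every polytopal fan $\Si$ with complex $T$, one can assign a class $[\Si]$ of charts on $C(T)$ with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For every anchor, every section $L$ and every $\psi\in[L]$, the chart $(\psi\times\id)\circ F_L^{-1}$ lies in~$[\Si]$.
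\item The class is unchanged by linear isomorphisms and by small motions of the rays.
\item The class is unchanged by stellar subdivisions, at arbitrary real points.
\item If $\Si$ is a twisted product of $K_1$ and $K_2$, then $\psi_1\times\psi_2\in[\Si]$ for all $\psi_i\in[K_i]$.
\item If $\Si$ is smooth, then $\iota_\Si\in[\Si]$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on the dimension~$n$. For $n\le1$ there is only one class. Let $n\ge2$. Note that $M_a\times M_b\subseteq M_{a+b}$.

\step{Step 1. Shears.}
Let $f$ be a homogeneous piecewise linear function on $\rr^{n-1}$, integer on lattice points. We claim that the \emph{shear} $(x,t)\mapsto(x,t+f(x))$ lies in~$M_n$.

The function $f$ is linear on the cones of some smooth polytopal fan. So it is an integer combination of the functions $\chi_p$, where $\chi_p$ is linear on each cone, equals $1$ at the primitive vector of the ray $p$, and vanishes on the other rays. Take the anchor on~$p$. By (1), (5) and \eqref{eq:time} in dimension $n-1$, there is a map $\phi\in M_{n-1}$ with
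\begin{equation}\label{eq:courant}
\chi_p\,=\,\max\{x_{n-1},0\}\circ\phi .
\end{equation}
Thus the shear by $\chi_p$ is conjugate to $\mu$ in $M_n$, which proves the claim.

\step{Step 2. Changing the section.}
Fix an anchor $s$. We claim that all charts in (1) lie in one class, which we denote by $[\Si,s]$.

Consider a block $R_j$ with $0<j<m$. In $V/\rr s$ we have a point
$$
w\,=\,\sum_{i\in\tau^-}|c_i|\,b_i\,=\,\sum_{i\in\tau^+}c_i\,b_i\,.
$$
It lies in the relative interior of the face $\tau^-$ of $L_j$, and of the face $\tau^+$ of $L_{j+1}$. The stellar subdivisions of $L_j$ and $L_{j+1}$ at $w$ coincide. (Subdividing at a point of a ray changes nothing.) The resulting identification of $C(L_j)$ with $C(L_{j+1})$ replaces $\theta_j(y)\one_{\tau^-}$ by $\theta_j(y)\one_{\tau^+}$, so it equals~$H_j$. By (3) in dimension $n-1$, the map $H_j$ carries $[L_j]$ to $[L_{j+1}]$. By \eqref{eq:trans}, the two charts on $C(T)$ differ by a shear and an element of $M_{n-1}$. Step~1 now gives the claim. The section $L_m$ does not depend on $h$, so neither does $[\Si,s]$.

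\step{Step 3. Moving the rays and the anchor.}
Let $(\Si',s')$ be sufficiently close to $(\Si,s)$, with flow~$\Phi'$. We claim that $[\Si',s']=[\Si,s]$.

By Lemma~\ref{l:sec}, the complexes $L_1,\ldots,L_m$ are sections for both pairs. By (2) in lower dimensions, their classes are the same for both pairs, and so are the classes of all link fans of nonempty faces.

Consider a block $\tau*K$ of $(\Si,s)$. In each of its maximal cones, the coordinates of $s'$ indexed by $\tau$ have the same signs as those of~$s$. The other coordinates are those of the image of $s'$ in the link fan $\Si'/\tau$. Let $\Psi$ be the flow on $C(K)$ anchored at this image, or the trivial flow if the image is zero. Comparing velocities, we see that inside the block
\begin{equation}\label{eq:prod}
\Phi^t(x,z)=(x+tv,\,z),\qquad \Phi'^{\,t}(x,z)=(x+tv,\,\Psi^tz).
\end{equation}
By (1) for the link fan, there is a chart $\psi_K\in[\Si/\tau]$ in which $\Psi^t$ is the translation by $te$. Here $e$ is a coordinate vector or zero.

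By \eqref{eq:prod}, both flows cross each block from bottom to top in the same time. So we can form hybrid flows, which follow $\Phi'$ in the blocks below a given section and $\Phi$ in the blocks above it. Each hybrid gives charts as in (1). Their class does not depend on the section $L_j$ used. Indeed, each transition between consecutive sections is a transition of $\Phi$ or of $\Phi'$, and Step~2 applies. It remains to compare two hybrids that differ in a single block $R_j=\tau*K$. Let $F$ and $F'$ be their parametrizations from a common section, where $F'$ uses $\Phi'$ in~$R_j$.

First let $0<j<m$, and use the section~$L_j$. Write the points of the bottom as $(y,z)$ with $z\in C(K)$, and put $t^+=\max\{t,0\}$. By \eqref{eq:prod},
\begin{equation}\label{eq:compare}
F'(y,z,t)\,=\,F\big(y,\ \Psi^{\min\{t^+,\,\theta_j(y)\}}z,\ t\big).
\end{equation}
Over the rest of $C(L_j)$, the maps $F$ and $F'$ agree.

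We now choose a convenient chart on $L_j$. Take the point $w$ of Step~2 as an anchor for the fan~$L_j$. The last block is the star of $\tau^-$, which is the bottom of~$R_j$. The last section is $(\ptl\tau^-*\ptl\tau^+)*K$. The cones of $\ptl\tau^-*\ptl\tau^+$ fill the image of $\langle\tau\rangle$, so this section is a twisted product with second factor $\Si/\tau$. By (1), (4) and \eqref{eq:time}, the class $[L_j]$ contains a chart with coordinates $(p,q,r)$ such that:
\begin{itemize}
\item the bottom of $R_j$ is the half-space $\{r\ge0\}$;
\item on this half-space, $q=\psi_K(z)$, $r=\theta_j(y)$, and $p$ depends only on~$y$.
\end{itemize}
In these coordinates, \eqref{eq:compare} says that $F^{-1}F'$ is the map
$$
(p,q,r,t)\,\longmapsto\,\big(p,\ q+\min\{t^+,r^+\}\,e,\ r,\ t\big).
$$
This is a shear along $e$, so it lies in $M_n$ by Step~1.

For $j=m$, the section $L_m=\ptl\tau*K$ is itself a twisted product. In a product chart, $F^{-1}F'$ is the shear along $e$ by~$t^+$. For $j=0$, use $L_1$ in the same way, and get the shear by $\min\{t,0\}$. This proves the claim.

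\step{Step 4. Conclusion.}
The set of anchors is connected, so $[\Si,s]$ does not depend on $s$ by Step~3. Call this class $[\Si]$. Properties (1) and (2) follow.

For (3), take the anchor to be the center of the subdivision. The two fans then have the same last section and the same flow.

For (4), we may assume by (2) that $\Si=K_1\times K_2$, with $K_1$ of positive dimension. Take the anchor in the first factor. The flow acts on the first factor only, and the sections are $L\times K_2$, where $L$ is a section of~$K_1$. Now apply (1), and (4) in dimension $n-1$.

By (4), property (5) holds for the fan of coordinate orthants. By (3), it is preserved by blowups and their inverses. Theorem~\ref{t:weak} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
We have seen that $M_n\subseteq\cL_n$. Conversely, let $g\in G_n$, and let $g_t$ be a linear isotopy from a linear map $g_0$ to $g_1=g$. Choose a smooth polytopal fan $\Si$, with complex $T$, such that $g$ is linear on its cones and $g\Si$ is polytopal. Then $g\Si$ is smooth, with tautological chart $g\circ\iota_\Si$.

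Apply Lemma~\ref{l:family} to the family $g_t$. We obtain an iterated stellar subdivision $\Si^*$ of $\Si$ with all fans $g_t\Si^*$ polytopal. By (2) and (3), we have the following equalities of classes of charts on $C(T)$:
$$
[\Si]\,=\,[g_0\Si]\,=\,[g_0\Si^*]\,=\,[g_1\Si^*]\,=\,[g\Si].
$$
By (5), this class contains both $\iota_\Si$ and $g\circ\iota_\Si$. Hence $g\in M_n$. \qed

\subsection{Real maps}
The theorem of Adiprasito and Pak shows that integral maps see the whole topological obstruction.

\begin{prop}\label{p:real}
Every $f\in\PL_n$ can be written as $\beta^{-1}g\alpha$, where $g\in G_n$, and $\alpha,\beta$ are linearly isotopic to the identity. In particular, $G_n=M_n$ if and only if $\PL_n=\cL_n$.
\end{prop}

\begin{proof}
Let $O$ be the fan of orthants. Choose an iterated stellar subdivision $\Si$ of $O$ such that $f$ is linear on its cones and $f\Si$ refines~$O$. Apply Theorem~\ref{t:AP} to the triangulations of the boundary of the cross-polytope given by $f\Si$ and~$O$. After subdividing $\Si$ further, both $\Si$ and $f\Si$ are iterated stellar subdivisions of~$O$.

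In both sequences of subdivisions, each center is a positive combination of earlier generators. Move all coefficients continuously to~$1$. This deforms $\Si$ and $f\Si$ to smooth fans, and gives conewise linear maps $\alpha$ and $\beta$ onto them, both linearly isotopic to the identity. By rescaling along the rays, we can arrange that $g=\beta f\alpha^{-1}$ takes primitive generators to primitive generators. Then $g\in G_n$. The last claim follows from Theorem~\ref{t:main}, since $\cL_n$ is a group.
\end{proof}

\section{Proof of the tropical Noether theorem, and dimension five}\label{s:smooth}

We use two theorems on $S^3$. Cerf \cite{Cer68} proved that $\Diff^+(S^3)$ is connected. Hatcher \cite{Hat83} proved that the inclusion of $\mathrm{SO}(4)$ into it is a homotopy equivalence.

\subsection{Preparation: small links}
For a polytopal fan $K$ in $\rr^c$, let $\cP(K)$ be the space of orientation preserving homeomorphisms that are linear on the cones of $K$ and take $K$ to a polytopal fan. It is an open subset of a finite dimensional vector space.

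\begin{lemma}\label{l:steinitz}
For $1\le c\le3$, the inclusion $\GL^+_c(\rr)\subseteq\cP(K)$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
The ways to rescale the generators of a polytopal fan into the vertices of a convex polytope are parametrized by positive strictly convex functions. These form an open convex set. So do the positions of the origin inside a polytope. Hence $\cP(K)$ is homotopy equivalent to the space of oriented convex realizations of a simplicial $c$-polytope. That space is the product of the group of orientation preserving affine maps and a contractible space. This is elementary for $c\le2$. For $c=3$ it is Steinitz's theorem, in the form of \cite[\S13.3]{RG96}.
\end{proof}

With Lemma~\ref{l:family}, this gives $\PL_n=\cL_n$ for $n\le3$. So Theorem~\ref{t:low} holds in these dimensions.

\subsection{Piecewise smooth maps}
Let $\Si$ be a polytopal fan in $\rr^n$. Consider a continuous, positively homogeneous map $f:\rr^n\to\rr^n$ of topological degree one. Assume that on each maximal cone, away from the origin, $f$ is smooth with positive Jacobian.

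Let $\rho$ be a nonzero face, and let $x\in\rho$ be nonzero. Write $\rr^n=\langle\rho\rangle\oplus\rho^\perp$. The differentials of $f$ at $x$, on the maximal cones containing $\rho$, combine into a piecewise linear map
$$
(\xi,z)\,\longmapsto\,\Lambda_x\big(\xi+\eta_x(z),\ \nu_x(z)\big).
$$
Here $\Lambda_x$ is the differential on one fixed such cone, and $\eta_x,\nu_x$ are linear on the cones of $\Si/\rho$. We call $\nu_x$ the \emph{normal map}. We say that $f$ is \emph{admissible} if all normal maps are homeomorphisms, and \emph{polytopal} if all of them lie in the spaces $\cP(\Si/\rho)$. Both are open conditions on the first derivatives. Paths and homotopies of such maps are smooth in the parameters, and use a single fan.

We call $f$ \emph{smooth} if it is smooth away from the origin. Such a map is given by a diffeomorphism of $S^{n-1}$ and a positive function. So smooth admissible maps form a space homotopy equivalent to $\Diff^+(S^{n-1})$.

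\begin{lemma}\label{l:secant}
Every admissible map is joined by an admissible path to an element of $\PL_n^+$. Two elements of $\PL_n^+$ joined by an admissible path are linearly isotopic.
\end{lemma}

\begin{proof}
Subdivide $\Si$ into small cones of bounded shape. Replace $f$ by the conewise linear map $f'$ that agrees with it on the rays. By the secant approximation theorem (\cite{Whi40}, \cite[\S9]{Mun66}), the derivatives of $f'$ are close to those of $f$, uniformly in a compact family. So all Jacobians along the segment from $f$ to $f'$ are positive, and all degrees stay equal to one. A conewise linear map of degree one with positive determinants is a homeomorphism. Hence the segment is admissible, and $f'\in\PL_n^+$. Applied to a path, the construction gives a linear isotopy and does not change conewise linear endpoints.
\end{proof}

\begin{lemma}\label{l:poly}
A compact family of admissible maps becomes polytopal after stellar subdivisions of~$\Si$.
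\end{lemma}

\begin{proof}
For each face $\rho$, the normal maps form a compact family. Lemma~\ref{l:family} gives a refinement $R_\rho$ of $\Si/\rho$ with polytopal image under all of them. Choose an iterated stellar subdivision $\Si^*$ that refines the preimage of $R_\rho$ in the star of $\rho$, for every~$\rho$. It carries a function $\omega$ that is strictly convex on each cone of~$\Si$.

Let $\rho^*$ be a face of $\Si^*$ whose relative interior lies in that of~$\rho$. Subtracting a linear function, we may assume that $\omega$ vanishes on $\rho^*$, so that it descends to $\Si^*/\rho^*$. Transport it by a normal map, and add a large multiple of a strictly convex function for the image of~$R_\rho$. As in \eqref{eq:star}, the sum is strictly convex on the image of $\Si^*/\rho^*$.
\end{proof}

\subsection{Smoothing along a face}
Let $A$ be a point or an interval. Let $f_a$, $a\in A$, be a polytopal family that is smooth for $a$ near~$\ptl A$. Let $\rho$ be a nonzero face such that all $f_a$ are smooth near the proper faces of~$\rho$. A \emph{straightening} along $\rho$ is a homotopy $\nu^r_{a,x}$, $r\in[0,1]$, from the normal maps to linear maps. We require that it is invariant under scaling of $x$, and constant in $r$ when $a$ is near $\ptl A$ or $x$ is near~$\ptl\rho$.

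\begin{lemma}\label{l:face}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose there is a straightening inside $\cP(\Si/\rho)$. Then $f_a$ is homotopic, through polytopal families, to a family that is smooth near~$\rho$. The homotopy is constant near $\ptl A$, and near the other faces of dimension at most $\dim\rho$.
\item Suppose $A$ is an interval, and there is a straightening through polytopal admissible maps on $\Si/\rho$. Then a polytopal family as at the end of \textup{(i)} still exists, although we claim no homotopy.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit $a$ from the notation. Write points near $\rho$ as $(x,z)$, and put $u=|z|/|x|$. Let $Z$ be a closed set of pairs $(a,x)$, invariant under scaling and away from $\ptl A$ and $\ptl\rho$, outside of which $f$ is smooth along $\rho$ and the straightening is constant.

Consider the first order model
$$
f_0(x,z)\,=\,f(x,0)+\Lambda_x\big(\eta_x(z),\,\nu_x(z)\big).
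$$
On each cone, $f_0-f=O(u^2|x|)$, with derivative $O(u)$. Take a scale invariant cutoff $\chi(a,x)$, equal to $1$ near $Z$ and vanishing near $\ptl A$ and~$\ptl\rho$. Take also a bump function $\beta$, equal to $1$ near~$0$. Adding $r\chi\,\beta(u/\varepsilon)\,(f_0-f)$ changes the derivatives by $O(\varepsilon)$. It preserves smoothness along $\rho$ outside of~$Z$. For small $\varepsilon$ this is a homotopy of polytopal families, so we may assume that $f=f_0$ near~$Z$.

Now let $\lambda(u)\in[0,1]$ equal $1$ near $u=0$, vanish for $u\ge\delta$, and satisfy $|u\lambda'(u)|\le\delta$. Such a function exists for every $\delta>0$, since $\int du/u$ diverges. For $(a,x)$ near $Z$ and $u\le\delta$, put
$$
f^r(x,z)\,=\,f(x,0)+\Lambda_x\Big(\big(1-r\lambda(u)\big)\,\eta_x(z),\ \nu_x^{\,r\lambda(u)}(z)\Big).
$$
Elsewhere put $f^r=f$. The two formulas agree where they overlap, since $\eta_x=0$ outside of~$Z$. Up to an error $O(\delta)$, the derivatives of $f^r$ are those of the maps
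$$
(\xi,z)\,\longmapsto\,\Lambda_x\big(\xi+(1-r')\eta_x(z),\ \nu_x^{r'}(z)\big),\qquad r'\in[0,1].
$$
These maps form a compact family with positive Jacobians. Their normal maps along faces strictly containing $\rho$ are those of $\nu_x^{r'}$, up to linear maps, and so have polytopal image. In case (i), the normal map of $f^r$ along $\rho$ is $\nu^r_x$ up to a linear map. Hence all $f^r$ are polytopal for small~$\delta$. The map $f^1$ is smooth near $\rho$, because $\nu^1_x$ is linear and $\lambda=1$ there.

In case (ii), we use only $f^1$. The nonlinear maps $\nu_x^{r'}$ enter its formula only where $z\ne0$, so it is piecewise smooth, and the same estimate applies. Its degree is one, by continuity in~$a$.
\end{proof}

When $\Si/\rho$ has dimension at most three, Lemma~\ref{l:steinitz} provides a straightening as in (i). Indeed, the normal maps are already linear near $\ptl A$ and $\ptl\rho$, and the relative homotopy groups of the pair $(\cP,\GL^+)$ vanish. We can therefore treat the faces in order of increasing dimension, and obtain the following.
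\begin{equation}\label{eq:smooth}
\begin{minipage}{0.85\textwidth}\itshape
Suppose $n\le4$, or $n=5$ and all $f_a$ are smooth near the rays. Then $f_a$ is homotopic to a smooth family, through polytopal families and relative to~$\ptl A$.
\end{minipage}
\end{equation}

\subsection{Proof of Theorem~\ref{t:low}}
It remains to treat $n=4$. Let $f\in\PL_4^+$. By Lemma~\ref{l:family}, it is polytopal on a suitable fan. By \eqref{eq:smooth}, an admissible path joins $f$ to a smooth map. By Cerf's theorem, this path extends to the identity. Lemma~\ref{l:secant} gives $f\in\cL_4$. Composing with a reflection, we get $\PL_4=\cL_4$. Now apply Theorem~\ref{t:main}. \qed

\subsection{Proof of Theorem~\ref{t:five}}
We construct a homomorphism from $\PL_5^+$ to $\pi_0\,\Diff^+(S^4)$.

\step{Step 1. Every $f\in\PL_5^+$ is joined to a smooth map by an admissible path.}
Choose a polytopal fan $\Si$ such that $f$ is linear on its cones and $f\Si$ is polytopal. Call a ray $p$ \emph{good} if its normal map can be joined to a linear map inside $\cP(\Si/p)$.

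A stellar subdivision of $\Si$ changes the link fan of an old ray by at most a stellar subdivision. So good rays stay good. The new ray, lying in the interior of a face $\rho$ with $\dim\rho\ge2$, is also good. Indeed, its link fan is a twisted product of $\ptl\rho$ and $\Si/\rho$, and its normal map has the form $(\xi+\eta(z),\nu(z))$ up to a linear map. Shrink $\eta$ to zero, and deform $\nu$ to a linear map by Lemma~\ref{l:steinitz}. All image fans along the way are twisted products of polytopal fans.

Since $\PL_4=\cL_4$, Lemma~\ref{l:family} makes any given ray good after stellar subdivisions of its link fan. These are induced by stellar subdivisions of~$\Si$. Treating the original rays in turn, we make all rays good. Now apply Lemma~\ref{l:face}(i) to the rays, and then \eqref{eq:smooth}.

\step{Step 2. Smooth maps joined by an admissible path are smoothly isotopic.}
We may assume that the path $f_a$ is constant near its ends. By Lemma~\ref{l:poly}, we may assume that it is polytopal. The normal maps along a ray form a polytopal loop of maps of~$\rr^4$. By \eqref{eq:smooth}, this loop is homotopic to a loop of smooth maps, relative to its ends. By Hatcher's theorem, it is further homotopic to a loop of linear maps. Hence Lemma~\ref{l:face}(ii) gives a new polytopal path with the same ends, smooth near all rays. By \eqref{eq:smooth}, it can be made smooth.

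\step{Step 3. The homomorphism.}
For $f\in\PL_5^+$, let $\Delta(f)\in\pi_0\,\Diff^+(S^4)$ be the class of a smooth map joined to $f$ by an admissible path. By Steps~1 and~2, this is well defined. Suppose $f_t$ joins $f$ to a smooth map $\varphi$, and $g_t$ joins $g$ to a smooth map~$\gamma$. Then $f_t\circ g$ followed by $\varphi\circ g_t$ is an admissible path from $fg$ to $\varphi\gamma$. So $\Delta$ is a homomorphism.

By Lemma~\ref{l:secant}, the map $\Delta$ is onto, and its kernel is $\cL_5^+$. By Proposition~\ref{p:real}, its restriction to $G_5^+$ is still onto. By Theorem~\ref{t:main}, the kernel of this restriction is~$M_5^+$.

The group $\pi_0\,\Diff^+(S^4)$ is abelian, since any two classes have representatives supported in disjoint disks. The group $M_5^+$ is perfect by Theorem~\ref{t:simple}, proved below. Hence $M_5^+$ is the commutator subgroup of~$G_5^+$. It is finitely generated, which gives the last claim. \qed

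\section{Proof of simplicity}\label{s:simple}

We prove Theorem~\ref{t:simple} with the double commutator argument of Higman and Epstein, see \cite{Eps70}.

The reflection $x_1\mapsto-x_1$ conjugates $\mu$ to $\mu^{-1}$. So $M_n^+$ is generated by $\SL_n(\zz)$ and $\mu$, and every conjugate of $\mu$ in $M_n$ is conjugate in $M_n^+$ to $\mu^{\pm1}$.

Let $N$ be a normal subgroup of $M_n^+$, and let $g\in N$ be nontrivial. An element of $G_n$ that preserves every ray is the identity. So there is an open cone $U$ with $gU\cap U=\varnothing$. If $a,b\in M_n^+$ are supported in $U$, then $[a,b]=[[a,g],b]\in N$.

Choose a smooth polytopal fan in which the star of some ray lies in~$U$. By Proposition~\ref{p:class} and \eqref{eq:time}, an element of $M_n$ takes this star onto the half-space $\{x_n\ge0\}$. Composing with the reflection if needed, we may take this element in~$M_n^+$. Hence $N$ contains all commutators of elements of $M_n^+$ supported in this half-space.

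Apply this to the shears
$$
a(x)=x+x_n^+\,e_2\,,\qquad b(x)=x+\min\{x_2^+,x_n^+\}\,e_1\,.
$$
Then $a^{-1}bab^{-1}$ is the shear along $e_1$ by $\max\{x_n-|x_2|,\,0\}$. This is the function $\chi_p$ of the ray $p=(0,1)$, in the smooth planar fan with rays $(\pm1,0)$, $(\pm1,1)$ and $(0,\pm1)$. By \eqref{eq:courant}, this shear is conjugate to $\mu$ in~$M_n$. So $N$ contains $\mu$ and all its conjugates in~$M_n$. Since $x_j=x_j^+-(-x_j)^+$, it contains all elementary matrices. Therefore $N=M_n^+$. \qed

\section{Final remarks and open problems}\label{s:finrem}

\subsection{Unweighted Oda's conjecture}\label{ss:oda}
Oda's conjecture asks for a common iterated blowup of any two smooth fans with the same support. It implies that every $g\in G_n$ is given by an isomorphism between two iterated blowups of the fan of orthants. Our proof uses Theorem~\ref{t:weak}, and gives no control over the order of blowups and their inverses. We do not obtain any new case of the conjecture.

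\subsection{Cluster transformations}
With the $(\max,+)$ convention, $\mu$ is the tropicalization of the birational map
$$
(z_1,z_2,\ldots,z_n)\,\longmapsto\,\big(z_1(1+z_2),\,z_2,\ldots,z_n\big).
$$
This map preserves the invariant volume form of the torus, and monomial maps preserve it up to sign. Tropicalization of subtraction-free maps respects composition. So Theorem~\ref{t:main} describes exactly the tropicalizations of the group these maps generate. For $n\le4$, every element of $G_n$ arises in this way.

\subsection{Higher dimensions}
By Proposition~\ref{p:real}, the equality $G_n=M_n$ is equivalent to a statement about linear isotopies, with no lattice in it. For related questions on linear moves, see \cite{HZ64}. The Alexander trick does not decide the matter, since the isotopy it provides is not linear on a fixed fan.

\begin{question}
Is $G_n=M_n$ for all $n$, provided that $\Diff^+(S^4)$ is connected?
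\end{question}

\subsection{Simplices and relations}
We treat spheres only. Thurston's groups of the simplex in \cite{CFP96} would need a version of Proposition~\ref{p:class} for fans with boundary. It is also natural to ask whether $G_3$ and $G_4$ are finitely presented, as $G_2$ is.

\end{document}
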